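\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=magenta,linkcolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prob}{Problem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{The Kneser--Poulsen inequality under curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bezdek and Connelly proved that contracting the centers of finitely many Euclidean disks does not increase the area of their union. We prove a comparison version of this theorem, in which the centers are moved from a surface of curvature at least $\kappa$ to a $\mathrm{CAT}(\kappa)$ surface. It holds for all $\kappa\in\R$, any number of disks and arbitrary radii, with a sharp constant given by the total curvatures. For $\kappa\ge0$ we also obtain comparison theorems in higher dimensions.
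\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

One of the basic open questions of discrete geometry is whether a union of balls can gain volume when its centers are moved closer together. Poulsen \cite{Pou} and Kneser \cite{Kne} raised it for congruent Euclidean balls. It is now usually stated as follows, where $B(p,r)$ is a closed ball and $|\cdot|$ denotes volume.

\textbf{Kneser--Poulsen conjecture in space forms.}\
\textit{Let $p_1,\ldots,p_\ell$ and $q_1,\ldots,q_\ell$ be points of $\R^n$, $\Sp^n$ or $\Hy^n$ with $d(q_i,q_j)\le d(p_i,p_j)$ for all $i,j$. Then $|\bigcup_iB(q_i,r_i)|\le|\bigcup_iB(p_i,r_i)|$ for all radii $r_i>0$.}

Csik\'os \cite{Cs98,Cs01} proved the conjecture for continuous contractions. Bezdek and Connelly proved it in $\R^2$ \cite{BC02} and for hemispheres in $\Sp^n$ \cite{BC04}. Gorbovickis \cite{Gor} treated $\Sp^2$ and $\Hy^2$ when the original union has simply connected interior, and Csik\'os and Horv\'ath \cite{CH} proved the dual statement for intersections in $\Hy^2$. In $\R^n$, the cases $\ell\le n+4$ and $\ell\le n+5$ were recently settled by Wu and Peng \cite{WP} and by Arman, Bondarenko, Prymak and Radchenko \cite{ABPR}. We refer to \cite{BLN} for a survey.

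All these results concern constant curvature, and there is a reason for this. Csik\'os and Kunszenti-Kov\'acs \cite{CK} showed that the conjecture does not extend to manifolds of non-constant curvature, and it already fails in elliptic space \cite{CM}. The search for inequalities of Kneser--Poulsen type on Riemannian manifolds, in spite of these obstructions, is mentioned by Aishwarya and Li \cite{AL}.

Two classical results indicate what such an inequality should look like. For one ball, the theorems of Bishop--Gromov and G\"unther compare volumes after a normalization. For contractions, Lang and Schroeder \cite{LS} proved Kirszbraun's extension theorem for maps from a space with a lower curvature bound to a space with an upper curvature bound. We therefore pose the question for two different manifolds.

\begin{prob}[\textbf{Kneser--Poulsen comparison problem}]\label{Prob1.1}
Let $M$ be a complete Riemannian manifold with sectional curvature at least $\kappa$, and let $N$ be a $\mathrm{CAT}(\kappa)$ manifold. Suppose that $p_1,\ldots,p_\ell\in M$ and $q_1,\ldots,q_\ell\in N$ satisfy
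\begin{equation}\label{1.1}
d_N(q_i,q_j)\le d_M(p_i,p_j),\qquad 1\le i,j\le \ell .
\end{equation}
For radii $r_i>0$, put
\[
U_M=\bigcup_{i=1}^\ell B(p_i,r_i)\subset M,\qquad U_N=\bigcup_{i=1}^\ell B(q_i,r_i)\subset N .
\]
Find a sharp bound for $|U_N|$ in terms of $|U_M|$, with a constant that does not depend on the balls or on their number.
\end{prob}

We solve Problem \ref{Prob1.1} for surfaces. For a complete surface $X$ with Gauss curvature $K$ and Euler characteristic $\chi(X)$, define
\begin{equation}\label{1.2}
\Theta_\kappa(X)=2\pi\chi(X)-\int_X(K-\kappa)\,dA .
\end{equation}

\begin{thm}\label{Thm1.1}
Let $\kappa\in\R$. Let $M$ be a complete surface with $K\ge\kappa$, and let $N$ be a $\mathrm{CAT}(\kappa)$ surface. If $\kappa>0$, assume that both are closed. If $\kappa\le0$, assume that both are diffeomorphic to the plane and that $K-\kappa$ is integrable on both. Then \eqref{1.1} implies
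\begin{equation}\label{1.3}
\Theta_\kappa(M)\,|U_N|\le\Theta_\kappa(N)\,|U_M|
\end{equation}
for every $\ell$ and all radii.
\end{thm}

For $\kappa>0$ the Gauss--Bonnet theorem gives $\Theta_\kappa(X)=\kappa|X|$. So \eqref{1.3} says that the balls cover a larger proportion of $M$ than of $N$. The constant is sharp for every $\kappa$; see subsection \ref{sec:6.4}. When $M=N$ is a model plane the constants cancel. We then recover the theorem of \cite{BC02}, and that of \cite{Gor} without its topological hypothesis.

For $\kappa\ge0$ the method also works in higher dimensions. Write $\omega_n$ for the volume of the unit ball of $\R^n$. The asymptotic volume ratio of a complete $n$-manifold $X$ is
\[
\vartheta(X)=\lim_{R\to\infty}\frac{|B(o,R)|}{\omega_nR^n}.
\]
It plays the same role below as in Brendle's isoperimetric inequality \cite{Bre}.

\begin{thm}\label{Thm1.2}
Let $m,k\ge2$. Let $M^m$ be complete with $\sec\ge0$, and let $N^k$ be a Cartan--Hadamard manifold with $\vartheta(N)<\infty$. Then \eqref{1.1} implies
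\[
\vartheta(M)\,\Big|\bigcup_{i}B\big((q_i,0),r_i\big)\Big|_{N\times\R^{m-2}}\le\vartheta(N)\,\Big|\bigcup_{i}B\big((p_i,0),r_i\big)\Big|_{M\times\R^{k-2}} .
\]
\end{thm}

For example, if the centers are contracted from $M^m$ into a plane $\R^2\subset\R^m$, then $|U_M|$ is at least $\vartheta(M)$ times the volume of the union of the resulting balls in $\R^m$.

In positive curvature, products are replaced by spherical suspensions. Let $\mu_2$ be the unit mass at $1$. For $n\ge3$, let $\mu_n$ be the probability measure on $(0,1)$ with density proportional to $s^2(1-s^2)^{(n-4)/2}$. For points $x_i$ of a closed surface $X$ and radii $r_i\in(0,\pi)$, put
\[
\sigma_n(X,(x_i))=\int_0^1\frac{\big|\{x\in X:\ s\cos\min(d(x,x_i),\pi)\ge\cos r_i\ \text{for some }i\}\big|}{|X|}\,d\mu_n(s).
\]
This is the proportion of the $n$-dimensional suspension of $X$ that is covered by the balls. For $X=\Sp^2$ it is the proportion of $\Sp^n$ covered by caps with centers on a great $2$-sphere.

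\begin{thm}\label{Thm1.3}
Let $m,k\ge2$. Let $M^m$ be closed with $\sec\ge1$, and let $N^k$ be a closed $\mathrm{CAT}(1)$ manifold. Assume \eqref{1.1} and $0<r_i<\pi$.
\begin{enumerate}
\item[(i)] If $k=2$, then $\sigma_m(N,(q_i))\le|U_M|/|M|$.
\item[(ii)] If $m=2$, then $|U_N|/|N|\le\sigma_k(M,(p_i))$.
\item[(iii)] If $r_i=\pi/2$ for all $i$, then $|U_N|/|N|\le|U_M|/|M|$ for all $m$ and $k$.
\end{enumerate}
\end{thm}

Part (iii) extends the theorem of \cite{BC04}, and may be read as a Riemannian form of Slepian's inequality \cite{Sle}.

The proofs take place on $M\times N$. We mix the distance functions of the two configurations with weights $a$ and $b$, and integrate a smoothed indicator of the union. Toponogov's theorem and Laplacian comparison yield a differential inequality for this integral in the variables $(a,b)$. For surfaces and $\kappa\neq0$ it is the one-dimensional wave inequality, and we integrate it along characteristics. The two volumes, together with the constants $\Theta_\kappa$, appear as boundary values on the axes. Passing to a product is the idea of the lifted motion in \cite{BC02}, and the integration by parts follows the standard proof of Slepian's inequality. On round spheres, the wave operator is the one behind \'Asgeirsson's mean value theorem \cite{Asg}. No motion of the centers and no Voronoi decomposition is needed, and this is what allows the curvature to vary.

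Section \ref{sec:2} contains the comparison results that we use. In section \ref{sec:3} we derive the differential inequality, and in section \ref{sec:4} we prove a comparison principle for it. Section \ref{sec:5} treats the boundary values on open manifolds. The theorems are proved in section \ref{sec:6}.

\section{Preliminaries}\label{sec:2}

All manifolds are smooth, connected, complete, without boundary, and of dimension at least two. Since $\Theta_\kappa$ is invariant under scaling, we assume from now on that $\kappa\in\{1,0,-1\}$. For the standard comparison theorems see \cite{BH,Pet}.

\begin{defn}
For $\kappa\le0$, a \emph{$\mathrm{CAT}(\kappa)$ manifold} is a simply connected manifold with $\sec\le\kappa$. A \emph{closed $\mathrm{CAT}(1)$ manifold} is a closed manifold with $\sec\le1$ and injectivity radius at least $\pi$.
\end{defn}

These are $\mathrm{CAT}(\kappa)$ metric spaces \cite[Chapter II.4]{BH}. In particular, the angles of a geodesic triangle, of perimeter less than $2\pi$ if $\kappa=1$, do not exceed those of its comparison triangle.

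Define non-increasing functions on $[0,\infty)$ by
\[
c_1(s)=\cos\min(s,\pi),\qquad c_0(s)=-\frac{s^2}{2},\qquad c_{-1}(s)=-\cosh s .
\]
We also put
\[
\gamma_\kappa(u,v)=\kappa uv,\quad\lambda_\kappa(u)=\kappa u\quad(\kappa=\pm1),\qquad\qquad\gamma_0(u,v)=u+v,\quad\lambda_0(u)=1 .
\]
In the model plane, a triangle with sides $s_1,s_2$, included angle $\alpha$ and third side $s$ satisfies the law of cosines
\begin{equation}\label{2.1}
c_\kappa'(s_1)\,c_\kappa'(s_2)\cos\alpha=c_\kappa(s)-\gamma_\kappa\big(c_\kappa(s_1),c_\kappa(s_2)\big).
\end{equation}

\begin{lem}\label{Lem2.2}
Let $X$ be an $n$-manifold, let $x_1,x_2\in X$, and put $h_i=c_\kappa(d(x_i,\cdot))$. Then, almost everywhere,
\begin{equation}\label{2.2}
|\nabla h_i|^2=c_\kappa(0)-\gamma_\kappa(h_i,h_i).
\end{equation}
If $\sec\ge\kappa$, then
\begin{align}
\ip{\nabla h_1}{\nabla h_2}&\le c_\kappa(d(x_1,x_2))-\gamma_\kappa(h_1,h_2)\quad\text{almost everywhere},\label{2.3}\\
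\int_X\ip{\nabla h_i}{\nabla\varphi}&\le n\int_X\lambda_\kappa(h_i)\,\varphi\label{2.4}
\end{align}
for every compactly supported Lipschitz function $\varphi\ge0$. If $X$ is a $\mathrm{CAT}(\kappa)$ manifold, closed when $\kappa=1$, then \eqref{2.3} and \eqref{2.4} hold with the opposite sign.
\end{lem}

\begin{proof}
Identity \eqref{2.2} follows from $|\nabla d(x_i,\cdot)|=1$. At a point $x$ outside the cut loci of $x_1$ and $x_2$, the left side of \eqref{2.3} equals the left side of \eqref{2.1}, where $s_i=d(x_i,x)$ and $\alpha$ is the angle at $x$. If $\sec\ge\kappa$, Toponogov's theorem gives $d(x_1,x_2)\le s$, and \eqref{2.3} follows. Inequality \eqref{2.4} is the distributional Laplacian comparison $\Delta h_i\ge-n\lambda_\kappa(h_i)$.

Let $X$ be a $\mathrm{CAT}(\kappa)$ manifold. For $\kappa\le0$ the functions $h_i$ are smooth, and the reversed inequalities follow from angle comparison and Hessian comparison.

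For $\kappa=1$, put $s_{12}=d(x_1,x_2)$. Angle comparison reverses \eqref{2.3} if $s_1+s_2+s_{12}<2\pi$. Suppose that $s_1,s_2<\pi$ and $s_1+s_2+s_{12}\ge2\pi$. Then $0<2\pi-s_1-s_2\le\min(s_{12},\pi)$, so
\[
c_1(s_{12})-h_1h_2\le\cos(s_1+s_2)-h_1h_2=-\sin s_1\sin s_2\le\ip{\nabla h_1}{\nabla h_2}.
\]
If $s_1\ge\pi$, then $h_1=-1$ and $\nabla h_1=0$ at $x$. Also $s_{12}+s_2\ge\pi$, which gives $c_1(s_{12})+h_2\le0$, as required. The case $s_2\ge\pi$ is the same.

Finally, for $\rho<\pi$ the function $h_i$ is smooth on $B_\rho=B(x_i,\rho)$, with $\Delta h_i\le-nh_i$. Hence
\[
\int_{B_\rho}\ip{\nabla h_i}{\nabla\varphi}\ge n\int_{B_\rho}h_i\varphi-\sin\rho\int_{\partial B_\rho}\varphi .
\]
The last term tends to zero as $\rho\to\pi$. Where $d(x_i,\cdot)\ge\pi$ we have $\nabla h_i=0$ and $h_i\varphi\le0$. This reverses \eqref{2.4}.
\end{proof}

We need two classical facts about open surfaces.

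\begin{lem}[Fiala, Hartman, Shiohama; see {\cite[Chapter 5]{SST}}]\label{Lem2.3}
If $X$ is a complete Riemannian plane with integrable curvature, then $\Theta_0(X)=2\pi\vartheta(X)$.
\end{lem}

\begin{lem}[Alexandrov, Bol, Fiala; see {\cite[\S2.2]{BZ}}]\label{Lem2.4}
A smooth Riemannian disk $D$ with area $A$ and boundary length $L$ satisfies
\[
L^2\ge A^2+2\Big(2\pi-\int_D(K+1)_+\Big)A .
\]
\end{lem}

Let us now fix the notation for the rest of the paper. We assume \eqref{1.1}, and $r_i<\pi$ if $\kappa=1$. Put
\[
f_i=c_\kappa(d_M(p_i,\cdot)),\qquad g_i=c_\kappa(d_N(q_i,\cdot)),\qquad t_i=c_\kappa(r_i).
\]
Write $f=(f_1,\ldots,f_\ell)$, $g=(g_1,\ldots,g_\ell)$ and $\one=(1,\ldots,1)$. Choose a smooth non-decreasing function $\eta$ with $\eta=0$ on $(-\infty,-1]$ and $\eta=1$ on $[0,\infty)$. For $0<\epsilon<1$ define
\[
F(z)=1-\prod_{i=1}^\ell\Big(1-\eta\Big(\frac{z_i-t_i}{\epsilon}\Big)\Big),\qquad G=\sum_{i=1}^\ell F_i ,
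\]
where subscripts on $F$ and $G$ denote partial derivatives. All derivatives of $F$ are bounded, and
\begin{equation}\label{2.5}
F_i\ge0,\qquad F_{ij}\le0\quad(i\ne j).
\end{equation}
The function $F$ and its derivatives vanish unless $z_i>t_i-\epsilon$ for some $i$. As $\epsilon\to0$, $F$ decreases to the indicator of the set where $z_i\ge t_i$ for some $i$. In particular,
\begin{equation}\label{2.6}
\int_MF(f)\to|U_M|,\qquad\int_NF(g)\to|U_N| .
\end{equation}
Constants $C$ may depend on $M$, $N$, the balls and $\epsilon$.

\section{A differential inequality on the product}\label{sec:3}

For $a,b>0$ define
\[
\Phi(a,b)=\int_{M\times N}F\big(af(x)+bg(y)\big)\,dx\,dy,\qquad\Psi(a,b)=\int_{M\times N}G\big(af(x)+bg(y)\big)\,dx\,dy .
\]
The integrands have compact support, locally uniformly in $(a,b)$, so $\Phi$ and $\Psi$ are smooth. For $\kappa=1$ they are smooth on all of $\R^2$.

\begin{prop}\label{Prop3.1}
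Let $M^m$ satisfy $\sec\ge\kappa$, and let $N^k$ be a $\mathrm{CAT}(\kappa)$ manifold, closed when $\kappa=1$. Then, for $a,b>0$,
\begin{align}
\kappa\Big(\Phi_{aa}+\frac ma\Phi_a\Big)&\ge\kappa\Big(\Phi_{bb}+\frac kb\Phi_b\Big)&&\text{if }\kappa=\pm1,\label{3.1}\\
\Psi_a+\frac m{2a}\Psi&\ge\Psi_b+\frac k{2b}\Psi&&\text{if }\kappa=0.\label{3.2}
\end{align}
\end{prop}

\begin{proof}
All integrals below are over $M\times N$, and the derivatives of $F$ are evaluated at $af+bg$. Put $P_{ij}=c_\kappa(d_M(p_i,p_j))$ and $Q_{ij}=c_\kappa(d_N(q_i,q_j))$. By \eqref{1.1} we have $P_{ij}\le Q_{ij}$, with equality for $i=j$. Hence \eqref{2.5} gives
\begin{equation}\label{3.3}
\int\sum_{i,j}F_{ij}P_{ij}\ge\int\sum_{i,j}F_{ij}Q_{ij}.
\end{equation}

Fix $y\in N$ and apply \eqref{2.4} on $M$ to $f_i$ and the test function $\varphi=F_i\ge0$, whose gradient is $a\sum_jF_{ij}\nabla f_j$. Summing over $i$ and integrating over $y$, we get
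\[
\frac ma\int\sum_iF_i\,\lambda_\kappa(f_i)\ge\int\sum_{i,j}F_{ij}\ip{\nabla f_i}{\nabla f_j}.
\]
On the right we use \eqref{2.2} for $i=j$, and \eqref{2.3} together with $F_{ij}\le0$ for $i\ne j$. This yields
\begin{equation}\label{3.4}
\int\sum_{i,j}F_{ij}\,\gamma_\kappa(f_i,f_j)+\frac ma\int\sum_iF_i\,\lambda_\kappa(f_i)\ge\int\sum_{i,j}F_{ij}P_{ij}.
\end{equation}
On $N$ both comparison inequalities are reversed, so the same computation gives
\begin{equation}\label{3.5}
\int\sum_{i,j}F_{ij}\,\gamma_\kappa(g_i,g_j)+\frac kb\int\sum_iF_i\,\lambda_\kappa(g_i)\le\int\sum_{i,j}F_{ij}Q_{ij}.
\end{equation}
For $\kappa=\pm1$, the left sides of \eqref{3.4} and \eqref{3.5} are the two sides of \eqref{3.1}. For $\kappa=0$ we have $\sum_{i,j}F_{ij}(f_i+f_j)=2\sum_iG_if_i$, so they are twice the two sides of \eqref{3.2}. The proposition now follows from \eqref{3.3}.
\end{proof}

\section{A comparison principle for the Euler--Poisson--Darboux operator}\label{sec:4}

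The next lemma is used for $\kappa=1$. Maximum principles of this kind for hyperbolic equations are classical, see \cite[Chapter 4]{PW}. We give a direct proof of the form that we need.

\begin{lem}\label{Lem4.1}
Let $n\ge2$ be an integer, and let $H\in C^\infty(\R^2)$ satisfy
\[
H_{aa}+\frac naH_a\ge H_{bb}+\frac2bH_b\qquad\text{for }a,b>0 .
\]
Then $H(1,0)\ge\int H(0,s)\,d\mu_n(s)$.
\end{lem}

\begin{proof}
Put $u(a,b)=b\,H(a,|b|)$ and $\mathcal L=\partial_a^2+\frac na\partial_a-\partial_b^2$. The function $u$ is locally $C^{1,1}$ and odd in $b$, and $\mathcal Lu\ge0$ for $a,b>0$. Let $\rho$ be the probability density on $(-1,1)$ proportional to $(1-\xi^2)^{(n-2)/2}$, and define
\[
u_0(b)=u(0,b),\qquad\hat u(a,b)=\int_{-1}^1u_0(b+a\xi)\,\rho(\xi)\,d\xi .
\]
Since $((1-\xi^2)\rho)'=-n\xi\rho$, an integration by parts gives
\[
\frac na\hat u_a=\int_{-1}^1(1-\xi^2)\,u_0''(b+a\xi)\,\rho\,d\xi=\hat u_{bb}-\hat u_{aa}.
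\]
So $w=u-\hat u$ is locally $C^{1,1}$ and odd in $b$, it vanishes at $a=0$, and $\mathcal Lw\ge0$ almost everywhere in $\{a,b>0\}$.

We claim that $w\ge0$ on the triangle $T=\{a,b\ge0,\ a+b\le2\}$. Put $\nu=n/2\ge1$ and $v=a^\nu w$. Then
\[
v_{aa}-v_{bb}=a^\nu\mathcal Lw+\frac{\nu(\nu-1)}{a^2}\,v .
\]
On bounded sets $v=O(a^{\nu+1})$ and $v_a=O(a^\nu)$, so $v$ has zero Cauchy data at $a=0$. By d'Alembert's formula and oddness in $b$, for $(a,b)\in T$ we have
\[
v(a,b)=\frac12\int_0^a\int_{|b-(a-s)|}^{b+(a-s)}(v_{aa}-v_{bb})(s,\beta)\,d\beta\,ds .
\]
The region of integration lies in $T$, and the inner interval has length at most $2(a-s)$. Let $\Lambda\ge0$ be the least number such that $v\ge-\Lambda a^{\nu+1}$ on $T$. Then
\[
v(a,b)\ge-\Lambda\,\nu(\nu-1)\int_0^a(a-s)s^{\nu-1}\,ds=-\frac{\nu-1}{\nu+1}\,\Lambda a^{\nu+1}.
\]
Hence $\Lambda\le\frac{\nu-1}{\nu+1}\Lambda$, so $\Lambda=0$ and the claim holds.

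As $w(1,0)=0$, the claim gives $w_b(1,0)\ge0$. This means
\[
H(1,0)\ge\int_{-1}^1u_0'\,\rho\,d\xi=2\int_0^1\big(sH(0,s)\big)'\rho(s)\,ds .
\]
For $n=2$ the right side is $H(0,1)$. For $n\ge3$ we have $\rho(1)=0$, and the right side equals $\int_0^1H(0,s)(-2s\rho'(s))\,ds$. The function $-2s\rho'(s)$ has integral one and is proportional to $s^2(1-s^2)^{(n-4)/2}$, so it is the density of $\mu_n$.
\end{proof}

\section{Boundary values on open manifolds}\label{sec:5}

For $\kappa\le0$, the support of the integrand of $\Phi$ spreads over one factor when $a$ or $b$ tends to zero. The three lemmas below show that this factor contributes only through $\vartheta$ or $\Theta_{-1}$.

\begin{lem}\label{Lem5.1}
Let $\kappa=0$, and let $(X^n,h)$ be either $(M,f)$ or $(N,g)$, with $\vartheta(X)<\infty$. Let $u_\delta\in(-\infty,0]^\ell$ converge to $u$ as $\delta\to0$. Then
\[
\lim_{\delta\to0}\delta^{n/2}\int_XG(u_\delta+\delta h)=2\pi\vartheta(X)\int_{\R^{n-2}}F\Big(u-\frac{|v|^2}2\one\Big)\,dv .
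\]
For $0<\delta<1$, the expression under the limit is bounded independently of $\delta$ and $u_\delta$.
\end{lem}

\begin{proof}
Fix $o\in X$ and put $\varrho=\sqrt\delta\,d(o,\cdot)$. The integrand vanishes unless $\varrho\le C$, which gives the uniform bound. On the set $\{\varrho\le C\}$ we have $\delta h_i=-\varrho^2/2+O(\sqrt\delta)$. For each $s>0$,
\[
\delta^{n/2}\,|\{\varrho\le s\}|\to\vartheta(X)\,\omega_ns^n .
\]
Since $G$ is Lipschitz, the limit in the lemma equals $\vartheta(X)\int_{\R^n}G(u-\frac12|v|^2\one)\,dv$. It remains to integrate over two of the coordinates, using
\[
\int_{\R^2}G\Big(z-\frac{|v|^2}2\one\Big)\,dv=-2\pi\int_0^\infty\frac d{ds}F(z-s\one)\,ds=2\pi F(z).\qedhere
\]
\end{proof}

In the remaining two lemmas $\kappa=-1$, and $M,N$ are as in Theorem \ref{Thm1.1}. We write $\Theta=\Theta_{-1}$. For $u\in(-\infty,0]^\ell$ and $\delta>0$ define
\[
E_M(u,\delta)=\frac\partial{\partial\delta}\Big(\delta\int_MF(u+\delta f)\Big),\qquad E_N(u,\delta)=\frac\partial{\partial\delta}\Big(\delta\int_NF(u+\delta g)\Big).
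\]

\begin{lem}\label{Lem5.2}
Assume that $\Theta(M)>0$. Then $E_M(u,\delta)\le0$, and
\[
\limsup_{\delta\to0}E_M(u,\delta)\le-\Theta(M)F(u).
\]
\end{lem}

\begin{proof}
Put $I(A)=\sqrt{A^2+2\Theta(M)A}$. By Lemma \ref{Lem2.4}, every smooth disk in $M$ satisfies $L\ge I(A)$. Filling the holes of a compact smooth domain in the plane $M$ increases its area, shortens its boundary, and leaves a disjoint union of disks. Since $I$ is increasing and subadditive, $L\ge I(A)$ holds for all compact smooth domains. By the coarea formula, Sard's theorem and smooth approximation,
\begin{equation}\label{5.1}
\int_M|\nabla\varphi|\ge\int_0^\infty I\big(|\{\varphi>s\}|\big)\,ds
\end{equation}
for every compactly supported Lipschitz function $\varphi\ge0$. In particular $\int|\nabla\varphi|\ge\int\varphi$. Applied to a cutoff of $B(o,R)$, this gives $|B(o,R+1)|\ge2|B(o,R)|$. Thus $M$ has infinite area.

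Now take $\varphi=F(u+\delta f)$ and $A_\delta(s)=|\{\varphi>s\}|$. Since $|\nabla f_i|\le-f_i$ and $F_i\ge0$, we have $|\nabla\varphi|\le-\delta\sum_iF_if_i$. By \eqref{5.1},
\[
E_M(u,\delta)=\int_M\Big(\varphi+\delta\sum_iF_if_i\Big)\le\int_M(\varphi-|\nabla\varphi|)\le-\int_0^1\big(I(A_\delta(s))-A_\delta(s)\big)\,ds\le0 .
\]
As $\delta\to0$, the function $\varphi$ tends to the constant $F(u)$ locally uniformly. So $A_\delta(s)\to\infty$ for every $s<F(u)$. Since $I(A)-A\to\Theta(M)$ as $A\to\infty$, Fatou's lemma gives the second assertion.
\end{proof}

\begin{lem}\label{Lem5.3}
There is a constant $C$ such that, for all $u\in(-\infty,0]^\ell$ and $0<\delta<\frac12$,
\[
E_N(u,\delta)\ge-\Theta(N)F(u)-C\delta\log\frac1\delta .
\]
\end{lem}

\begin{proof}
Fix $o\in N$ and put $r=d(o,\cdot)$. Let $A(R)$ and $L(R)=A'(R)$ be the area and the perimeter of $B(o,R)$. Since $K\le-1$, the Gauss--Bonnet theorem gives
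\[
L'(R)=2\pi-\int_{B(o,R)}K\le\Theta(N)+A(R).
\]
Therefore $(e^R(L-A))'\le\Theta(N)e^R$ and $(e^{-R}(L+A))'\le\Theta(N)e^{-R}$. Integrating from $0$, we obtain $L-A\le\Theta(N)(1-e^{-R})$ and $L+A\le\Theta(N)(e^R-1)$. Hence
\begin{equation}\label{5.2}
L(R)-A(R)\le\Theta(N),\qquad L(R)\le\Theta(N)\sinh R .
\end{equation}

The reversed inequality \eqref{2.3}, for the points $o$ and $q_i$, reads
\[
-\sinh r\,\ip{\nabla g_i}{\nabla r}\ge-\cosh d(o,q_i)-g_i\cosh r .
\]
Since $-g_i>0$ and $\coth r>1$, it follows that $g_i\ge\ip{\nabla g_i}{\nabla r}-C/\sinh r$.

Put $\varphi=F(u+\delta g)$. This function and the derivatives $F_i(u+\delta g)$ are supported in $B(o,R_\delta)$, where $R_\delta=\log(1/\delta)+C$. Thus
\begin{align*}
E_N(u,\delta)=\int_N\Big(\varphi+\delta\sum_iF_ig_i\Big)&\ge\int_N\big(\varphi+\ip{\nabla\varphi}{\nabla r}\big)-C\delta\int_{B(o,R_\delta)}\frac1{\sinh r}\\
&\ge-\int_N\varphi\,(\Delta r-1)-C\delta\,\Theta(N)R_\delta ,
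\end{align*}
where we used the second bound in \eqref{5.2}. Now $\Delta r\ge\coth r>1$, and $0\le\varphi\le F(u)$ because $g_i<0$. So the first bound in \eqref{5.2} gives
\[
\int_N\varphi\,(\Delta r-1)\le F(u)\big(L(R_\delta)-A(R_\delta)\big)\le\Theta(N)F(u).
\]
The lemma follows.
\end{proof}

\section{Proofs of the main theorems}\label{sec:6}

\subsection{The case $\kappa=1$}\label{sec:6.1}

We first prove Theorem \ref{Thm1.3}. Note that
\[
\Phi(s,0)=|N|\int_MF(sf),\qquad\Phi(0,s)=|M|\int_NF(sg).
\]
If $k=2$, then by \eqref{3.1} Lemma \ref{Lem4.1} applies to $H=\Phi$ with $n=m$. It gives
\[
\frac1{|M|}\int_MF(f)\ge\int\Big(\frac1{|N|}\int_NF(sg)\Big)\,d\mu_m(s).
\]
Letting $\epsilon\to0$ proves (i). If $m=2$, we apply Lemma \ref{Lem4.1} to $H(a,b)=-\Phi(b,a)$ with $n=k$, and obtain (ii) in the same way.

For (iii), let $R$ and $S$ be independent positive random variables with densities proportional to $s^me^{-s^2/2}$ and $s^ke^{-s^2/2}$. Put
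\[
J(\tau)=\mathbb E\,\Phi\big(\sqrt\tau R,\sqrt{1-\tau}\,S\big),\qquad0\le\tau\le1 .
\]
For a bounded function $h$ with bounded derivative, integration by parts gives $\mathbb E[Rh(R)]=\mathbb E[h'(R)+mh(R)/R]$, and similarly for $S$. Hence, by \eqref{3.1},
\[
J'(\tau)=\frac12\,\mathbb E\Big[\Phi_{aa}+\frac ma\Phi_a-\Phi_{bb}-\frac kb\Phi_b\Big]\ge0\qquad(0<\tau<1),
\]
where $(a,b)=(\sqrt\tau R,\sqrt{1-\tau}\,S)$. So $J(1)\ge J(0)$. Now all $t_i$ are zero, and the condition $z_i\ge0$ is invariant under scaling. As $\epsilon\to0$ we therefore have $J(1)\to|N||U_M|$ and $J(0)\to|M||U_N|$. This proves (iii).

Theorem \ref{Thm1.1} for $\kappa=1$ and radii less than $\pi$ is the case $m=2$ of (i). If some $r_i\ge\pi$, then $U_M=M$ by the Bonnet--Myers theorem, and \eqref{1.3} is clear.\qed

\subsection{The case $\kappa=0$}\label{sec:6.2}

By \eqref{3.2}, the function
\[
J(a)=a^{m/2}(1-a)^{k/2}\,\Psi(a,1-a)
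\]
is non-decreasing on $(0,1)$. For $a\ge\frac12$, only the points $x$ of a fixed compact subset of $M$ contribute to $\Psi(a,1-a)$. Apply Lemma \ref{Lem5.1} on $N$ with $\delta=1-a$ and $u_\delta=af(x)$. By dominated convergence,
\[
\lim_{a\to1}J(a)=2\pi\vartheta(N)\int_{M\times\R^{k-2}}F\Big(f-\frac{|v|^2}2\one\Big).
\]
Exchanging the roles of the two factors, we also have
\[
\lim_{a\to0}J(a)=2\pi\vartheta(M)\int_{N\times\R^{m-2}}F\Big(g-\frac{|v|^2}2\one\Big).
\]
The inequality $f_i-\frac12|v|^2\ge t_i$ describes the ball $B((p_i,0),r_i)$ of $M\times\R^{k-2}$, and likewise for $g_i$. Comparing the two limits and letting $\epsilon\to0$ proves Theorem \ref{Thm1.2}.

Theorem \ref{Thm1.1} for $\kappa=0$ follows from the case $m=k=2$ and Lemma \ref{Lem2.3}.\qed

\subsection{The case $\kappa=-1$}\label{sec:6.3}

Since $\Theta(N)\ge2\pi$, inequality \eqref{1.3} is trivial when $\Theta(M)\le0$. So we assume that $\Theta(M)>0$. Put $\psi=ab\,\Phi$. For $m=k=2$ and $\kappa=-1$, inequality \eqref{3.1} becomes
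\begin{equation}\label{6.1}
\psi_{aa}-\psi_{bb}\le0\qquad\text{for }a,b>0 .
\end{equation}
Since $f_i,g_i\le-1$, the function $\psi$ vanishes when $a+b$ is large.

By \eqref{6.1}, the function $\psi_a-\psi_b$ is non-increasing in the direction $(1,1)$. It is eventually zero along every line in this direction, so $\psi_a\ge\psi_b$ everywhere. Again by \eqref{6.1}, the function $\psi_a+\psi_b$ is non-increasing in the direction $(1,-1)$. Hence, for $0<\delta<1$,
\begin{equation}\label{6.2}
2\psi_b(1,\delta)\le(\psi_a+\psi_b)(1,\delta)\le(\psi_a+\psi_b)(\delta,1)\le2\psi_a(\delta,1).
\end{equation}

The two ends of \eqref{6.2} are given by
\[
\psi_b(1,\delta)=\int_ME_N(f(x),\delta)\,dx,\qquad\psi_a(\delta,1)=\int_NE_M(g(y),\delta)\,dy .
\]
The first integrand vanishes outside a compact set that does not depend on $\delta$. So Lemma \ref{Lem5.3} gives
\[
\liminf_{\delta\to0}\psi_b(1,\delta)\ge-\Theta(N)\int_MF(f).
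\]
The second integrand is non-positive. So Lemma \ref{Lem5.2} and Fatou's lemma give
\[
\limsup_{\delta\to0}\psi_a(\delta,1)\le-\Theta(M)\int_NF(g).
\]
Together with \eqref{6.2}, these bounds show that $\Theta(M)\int_NF(g)\le\Theta(N)\int_MF(f)$. Letting $\epsilon\to0$ and using \eqref{2.6}, we obtain \eqref{1.3}. Theorem \ref{Thm1.1} is now proved for all $\kappa$.\qed

\subsection{Sharpness and remaining questions}\label{sec:6.4}

For $\kappa>0$, equality holds in \eqref{1.3} as soon as the balls cover $N$. For $\kappa=0$ and $\Theta_0(M)>0$, the ratio of the two sides tends to $1$ for a single ball of large radius, by Lemma \ref{Lem2.3}. So in these cases the constant is optimal for each pair $(M,N)$. For $\kappa=-1$, the next example shows that no better constant can be given in terms of $\Theta(M)$ and $\Theta(N)$.

\begin{ex}
Let $\alpha>0$. Let $\phi_j$ be a smooth function of constant sign, supported in $(1/j,2/j)$, with integral $1-\alpha$. Consider the plane with the metric $dr^2+h_j(r)^2d\theta^2$, where
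\[
h_j(r)=\sinh r-\int_0^r\sinh(r-s)\,\phi_j(s)\,ds>0 .
\]
Then $K+1=\phi_j/h_j$ and $\Theta=2\pi\alpha$. This surface can serve as $M$ if $\alpha\le1$, and as $N$ if $\alpha\ge1$. As $j\to\infty$, the area of the ball of radius $r$ about the origin tends to $\Theta\cdot(\cosh r-1)$. So \eqref{1.3} becomes an equality in the limit.
\end{ex}

\begin{ex}
The bound on the injectivity radius of $N$ cannot be dropped. Take $M=\Sp^2$, the round projective plane as $N$, and one ball of radius $\pi/2$. It covers all of $N$ but only half of $M$.
\end{ex}

Our results do not settle the Kneser--Poulsen conjecture in dimension three or higher. In dimensions $m=k\ge3$, inequality \eqref{3.1} still holds, but the operator in $b$ is no longer conjugate to $\partial_b^2$, and the proof of Lemma \ref{Lem4.1} does not apply. The higher-dimensional form of Problem \ref{Prob1.1} therefore remains.

\begin{prob}
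Let $n\ge3$, let $M^n$ be closed with $\sec\ge1$, and let $N^n$ be a closed $\mathrm{CAT}(1)$ manifold. Does \eqref{1.1} imply $|U_N|/|N|\le|U_M|/|M|$ for all radii?
\end{prob}

\end{document}
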